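# Cox rings and localization for symplectic resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Beilinson–Bernstein theorem for an arbitrary conical symplectic resolution. The parameters at which the global sections functor fails to be exact form precisely a union of rational hyperplanes, parallel to the walls of the Mori fan. Derived localization holds outside finitely many hyperplanes of the same kind. The proofs use a quantization of the Cox ring of the universal deformation. They do not require the resolution to be presented as a hamiltonian reduction of a vector space.

**Contents.** 1. Introduction. 2. Notation and the quantized Cox ring. 3. Highest weights and translation bimodules. 4. Proof of Theorem 1.4. 5. Proof of Theorem 1.5. 6. Appendix: Rationality of highest weights.

## 1. Introduction

**1.1.** Let $X\to Y$ be a conical symplectic resolution over $\mathbb C$. Thus $X$ is a smooth symplectic variety, projective and birational over the normal affine variety $Y$, and $\mathbb C^\times$ contracts $Y$ to a point and scales the symplectic form with positive weight. Put $\Lambda=\operatorname{Pic}X$ and $P=H^2(X,\mathbb C)=\Lambda\otimes\mathbb C$. For $\lambda\in P$, let $\mathcal D_\lambda$ be the quantization of $X$ with period $\lambda$, and let $A_\lambda$ be its algebra of global sections. We study the global sections functor
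$$\Gamma_\lambda:\ \operatorname{coh}\mathcal D_\lambda\longrightarrow A_\lambda\text{-mod}.$$

When $X$ is the cotangent bundle of a flag variety, $\Gamma_\lambda$ is exact for dominant $\lambda$ and is an equivalence for regular dominant $\lambda$ [BB]. When $X=\operatorname{Hilb}^n\mathbb C^2$, the algebra $A_\lambda$ is a spherical Cherednik algebra. Its localization theory [GS, KR] depends on knowing that the shift functors are equivalences away from finitely many rational parameters. Ginzburg, Gordon and Stafford [GGS] identified these functors with twisting by line bundles.

**1.2.** The aim of this paper is to find the analogues of "dominant" and "regular" for every $X$.

In this generality, Braden, Proudfoot and Webster [BPW] showed that $\Gamma_{\lambda+m\chi}$ is an equivalence if $\chi$ is ample and $m$ is large in terms of $\lambda$. For hamiltonian reductions, McGerty and Nevins gave a criterion for derived localization and sufficient conditions for exactness [MN1, MN2]. Bezrukavnikov and Losev [BL] conjectured that localization for quiver varieties is governed by finitely many hyperplanes. Losev [Lo3] proved full localization theorems in finite and affine type A. Rational arrangements of this kind also underlie the alcove picture in positive characteristic; see [Lo4].

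**1.3.** Namikawa [Na3] attaches to $Y$ a finite arrangement of rational linear hyperplanes in $P$, the *walls*. The ample cone of $X$ is one of its chambers. Let $\Delta\subset\operatorname{Hom}(\Lambda,\mathbb Z)$ be the set of primitive equations of the walls, taken with both signs. Let $\Delta^+$ consist of those that are positive on the ample cone. We write $\mathbb N=\mathbb Z_{\ge0}$.

**1.4.** The first result is the analogue of dominance. The condition it gives is both necessary and sufficient.

**Theorem.** *There are sets $E_\alpha\subset\mathbb Q$ for $\alpha\in\Delta$, each contained in $S_\alpha-\mathbb N$ for a finite set $S_\alpha\subset\mathbb Q$, such that for every $\lambda\in P$*
$$\Gamma_\lambda\text{ is exact}\iff \alpha(\lambda)\notin E_\alpha\ \text{ for all }\alpha\in\Delta^+.$$

In particular, exactness never fails in codimension two only. For a flag variety, $\Delta$ is the set of coroots and $E_\alpha=\{-1,-2,\dots\}$.

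**1.5.** The second result is the analogue of regularity.

**Theorem.** *There are finite sets $\Sigma_\alpha\subset\mathbb Q$ for $\alpha\in\Delta$ with the following properties.*

1. *If $\alpha(\lambda)\notin\Sigma_\alpha$ for all $\alpha\in\Delta$, then $A_\lambda$ has finite global dimension.*
2. *Whenever $A_\lambda$ has finite global dimension, $R\Gamma_\lambda$ is an equivalence of bounded derived categories. In that case $\Gamma_\lambda$ is an equivalence if and only if $\alpha(\lambda)\notin E_\alpha$ for all $\alpha\in\Delta^+$.*

**Corollary.** *There is an integer $N\geq1$ such that $\Gamma_\lambda$ is an equivalence unless $\alpha(\lambda)\in\frac1N\mathbb Z\cap(-\infty,N]$ for some $\alpha\in\Delta^+$.*

**1.6.** Two questions are left open. We prove that the parameters of infinite global dimension are *contained in* a finite rational arrangement, whereas [BL] predicts equality for a suitable arrangement. Also, the sets $E_\alpha$ are characterized in 3.2, but they are not computed.

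**1.7.** The proofs assemble all the shift bimodules into one algebra $B$, which quantizes the Cox ring of the universal deformation of $X$. It plays the part of the direct sum of the semi-invariant bimodules in [GGS], or of the differential operators on the basic affine space. The spectrum of the Cox ring is a rigid symplectic singularity. Since it has finitely many leaves, $B$ has finitely many highest weights, and rigidity forces them to be rational. To compute cohomology, we move from the ample chamber to its opposite, one wall at a time.

Several ingredients have precedents.

- Weight modules control torus reductions of Weyl algebras in [MV], and the algebra $C_\alpha$ of 3.2 is the Cartan subquotient of [BLPW].
- Cox rings are used to produce symplectic singularities in [FL].
- Section 3 uses finiteness arguments of the kind found in [ES] and [Lo5].
- The comparison across a wall is a quantum version of the method of [Te].
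- The appendix builds on [BK] and [BKK].

**1.8.** Section 2 constructs $B$. Section 3 defines the sets $E_\alpha$ and studies the locus where a translation bimodule degenerates. Theorems 1.4 and 1.5 are proved in Sections 4 and 5. The rationality statement is proved in the appendix by reduction modulo $p$.

## 2. Notation and the quantized Cox ring

**2.1. The universal deformation.** We may assume that $P\ne0$, since otherwise $X=Y$ is affine. We use the following results of Namikawa [Na2, Na3]; see also [BPW, §2].

The variety $X$ is the central fibre of a smooth $\mathbb C^\times$-equivariant symplectic family $(\mathcal X,\omega)\to P$, in which the form on the fibre over $p$ has class $p$. The variety $\mathcal X$ is simply connected, and $\Lambda=\operatorname{Pic}\mathcal X=H^2(\mathcal X,\mathbb Z)$. The cone $\mathcal Y=\operatorname{Spec}\mathbb C[\mathcal X]$ has $\mathcal X$ as a small crepant resolution, and each $\mathcal X_p\to\mathcal Y_p$ is a symplectic resolution.

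The chambers $\theta$ are the ample cones of the projective crepant resolutions $\mathcal X^\theta$ of $\mathcal Y$. Each $\mathcal X^\theta$ is again such a family, and its central fibre $X^\theta$ is a conical symplectic resolution. By Kawamata–Viehweg vanishing, nef line bundles on $\mathcal X^\theta$ and on $X^\theta$ have no higher cohomology.

We also use Kaledin's theorem that a variety with symplectic singularities has finitely many symplectic leaves [Ka1].

**2.2. The Cox ring.** Set
$$R=\bigoplus_{\chi\in\Lambda}R_\chi,\qquad R_\chi=\Gamma(\mathcal X,\mathcal O(\chi)),\qquad \widehat Y=\operatorname{Spec}R,\qquad T=\operatorname{Hom}(\Lambda,\mathbb C^\times).$$
Then $\operatorname{Lie}T=P^*$. The ring $R$ is the Cox ring of the klt cone $\mathcal Y$. It is therefore finitely generated and Gorenstein with canonical singularities [Br]. It is factorial because $\Lambda$ is free.

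For a relatively open face $F$ of the arrangement, let $U^F\subset\widehat Y$ be the locus where $R_\chi$ does not vanish identically, for a sufficiently divisible $\chi\in F\cap\Lambda$. This does not depend on $\chi$. For a chamber $\theta$, the set $U^\theta$ is a $T$-torsor over $\mathcal X^\theta$, and its complement has codimension at least two [HK].

**Proposition.** *The ring $R$ has a positive grading, compatible with $T$, for which the following hold.*

1. *$\widehat Y$ is a conical symplectic singularity, with bracket of degree $-d<0$. The action of $T$ is hamiltonian, with moment map $\widehat Y\to\mathcal Y\to P$.*
2. *The singular locus of $\widehat Y$ has codimension at least four, and $H^2(\widehat Y^{\rm reg},\mathbb C)=0$.*
3. *Every nonzero homogeneous $i$-form on $\widehat Y^{\rm reg}$ with $i>0$ has positive degree.*

*Proof.* Linearizing the line bundles grades $R$ by $\mathbb Z\times\Lambda$, with $\mathbb C$ in degree zero. Two nonzero elements of opposite nonzero degrees would be units. This is impossible, because a homogeneous unit trivializes its line bundle and the units of $\mathbb C[\mathcal Y]$ are constant. Hence some integral linear form is positive on all nonzero degrees, and we use it to grade $R$. On $\mathbb C[\mathcal Y]$ this only rescales the original grading.

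(1) This is the twistor construction of [Ka2] in several variables. Let $q:U\to\mathcal X$ be the torsor. We seek a $T$-invariant relative one-form $\vartheta$ on $U$ over $P$ whose value on the vector field of $x\in P^*$ is the function $x$, and which satisfies $d\vartheta=q^*\omega$.

The obstruction is the difference between $[\omega]$ and the tautological Chern class in $\mathbb H^2(\Omega^{\ge1}_{\mathcal X/P})$. This group injects into relative de Rham cohomology, since $H^1(\mathcal X,\mathcal O)=0$. The obstruction therefore vanishes by 2.1. Using $H^1(\mathcal X,\mathcal O)=0$ again, lift $\vartheta$ to an invariant absolute one-form, which we may take to be homogeneous.

Its differential has moment map $U\to P$, with the appropriate sign convention, and reduces to $\omega$ on each fibre. So it is nondegenerate. It extends to a symplectic form on $\widehat Y^{\rm reg}$. A rational Gorenstein variety with a symplectic form on its smooth locus has symplectic singularities [Na1, Theorem 6].

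(2) Suppose that $L$ is a leaf of codimension two. It meets no $U^\theta$, so the monoid of weights of $\mathbb C[\overline L]$ spans a proper subspace of $P$. Thus some nontrivial cocharacter $\beta$ fixes $L$ pointwise.

The fibres of $\widehat Y\to\widehat Y/\!/\beta$ have positive dimension, and $L$ embeds in the quotient. Hence, after possibly inverting $\beta$, there is a divisor on which all functions of positive $\beta$-weight vanish. This divisor misses some $U^\theta$, a contradiction.

Since $\Lambda=H^2(\mathcal X,\mathbb Z)$, the Leray spectral sequence gives $H^2(U,\mathbb C)=0$. The group $H^2(\widehat Y^{\rm reg},\mathbb C)$ injects into this one.

(3) Reflexive forms on klt varieties have functorial pull-backs [Ke]. Pull back a form $\gamma$ of degree $e$ along the action map $\mathbb A^1\times\widehat Y\to\widehat Y$. Its restriction to $\{t\}\times\widehat Y$ is $t^e\gamma$ for $t\neq0$ and is zero for $t=0$. Hence $e>0$. ∎

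**2.3. The algebra $B$.** Consider a $\mathbb Q$-factorial conical symplectic singularity whose singular locus has codimension at least four. Its filtered quantizations, and also its filtered Poisson deformations, are classified by the second cohomology of the smooth locus [Lo2]. Consequently:

> $R$ has a unique filtered quantization $B$, and every filtered Poisson deformation of $R$ is trivial.

By uniqueness, the filtered automorphism group of $B$ surjects onto the graded Poisson automorphism group of $R$. The kernel is unipotent. So the action of $T$ lifts, uniquely up to conjugacy, and $B=\bigoplus B_\chi$ with $\operatorname{gr}B_\chi=R_\chi$.

By Proposition 2.2(3), closed one-forms on $\widehat Y^{\rm reg}$ are exact, so filtered derivations of $B$ are inner. We obtain commuting elements $h_x\in B_0$, linear in $x\in P^*$ and with symbol $x$, such that $[h_x,a]=x(\chi)a$ for $a\in B_\chi$. They make $B_0$ an algebra over $\mathbb C[P]$. We write $h-\mu$ for the family of elements $h_x-x(\mu)$, and put
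$$Q_\mu=B/B(h-\mu).$$
This is a weight module, with weights in $\mu+\Lambda$. Every $\chi$ is nef on some $X^\theta$, so 2.1 shows that a basis of $P^*$ is a regular sequence on $R$. Hence $\operatorname{gr}Q_\mu=R/P^*R$.

**2.4. Microlocalization.** For bihomogeneous $f\in R$, let $B_f$ be the $\Lambda$-graded algebraic microlocalization of $B$. Each of its weight spaces has a complete filtration, and $\operatorname{gr}B_f=R_f$. Define $(Q_\mu)_f$ in the same way.

Let $U\subset\widehat Y$ be an open set stable under $T\times\mathbb C^\times$, and let $N$ be $B$ or $Q_\mu$. A finite cover of $U$ by principal open sets gives a Čech complex $R\Gamma(U,N)$ of $B$-modules. Its associated graded is the Čech complex of $\operatorname{gr}N$. We repeatedly use the following fact.

$(*)$ *If a complex has a complete exhaustive filtration and $H^i$ of its associated graded is zero, then its own $H^i$ is zero.*

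In particular, $R\Gamma(U,N)$ is independent of the cover, up to quasi-isomorphism.

**2.5.** The weight $\nu$ part of the microlocalization of $Q_\mu$ is a sheaf $\mathcal D_{\nu,\mu}$ on $X^\theta$, in the conical topology. It quantizes $\mathcal O(\nu-\mu)$, and
$$H^i(X^\theta,\mathcal D_{\nu,\mu})=H^i(U^\theta,Q_\mu)_\nu .$$

The sheaves $\mathcal D_{\lambda,\lambda}$ on $X$ are the fibres of a graded quantization of $\mathcal X$ over $P$. Their periods are therefore $\lambda+c$ for a constant $c$ [Lo1, §2.3]. We shift $h$ so that $c=0$. Then $\mathcal D_{\lambda,\lambda}=\mathcal D_\lambda$ and $A_\lambda=B_0/B_0(h-\lambda)$. We use the notation $\mathcal D_\lambda$ on every $X^\theta$, and write $\Gamma^\theta_\lambda$ for the global sections functor there.

Coherent modules are those admitting a good filtration. They correspond to the good equivariant modules of [BPW]. We need the following standard consequences of Serre's theorems and the smoothness of $X^\theta$; see [BPW, §§4–5].

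- **(S1)** Let $M$ be coherent and let $\chi\in\theta\cap\Lambda$. For $m\gg0$, the module $M$ is a quotient of a finite sum of copies of $\mathcal D_{\lambda,\lambda+m\chi}$, and $\operatorname{Ext}^{>0}(\mathcal D_{\lambda,\lambda+m\chi},M)=0$.
- **(S2)** The category $\operatorname{coh}\mathcal D_\lambda$ has finite homological dimension. The modules in (S1) generate its bounded derived category as a thick subcategory.

## 3. Highest weights and translation bimodules

**3.1.** Both finiteness statements of this section come from the next lemma.

**Lemma.** *Let $S$ be a finitely generated, connected, positively graded Poisson algebra. Let $s$ be zero or a Poisson central homogeneous element of positive degree. Suppose that each fibre of $s:\operatorname{Spec}S\to\mathbb C$ has finitely many leaves. Then the Poisson centre of $S$ is a finitely generated $\mathbb C[s]$-module.*

*Proof.* Associated primes of a Poisson module are Poisson ideals. Hence $S$ has a finite filtration by graded Poisson ideals in which each subquotient $N$ is torsion-free over some $S/\mathfrak p$, with $\mathfrak p$ a graded Poisson prime. The functor $N\mapsto N^c=\{n:\{S,n\}=0\}$ is left exact, so it suffices to show that each $N^c$ is finitely generated.

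Let $K=\operatorname{Frac}(S/\mathfrak p)$, with Poisson centre $K^c$. Elements of $K^c$ are constant on leaves. So $K^c=\mathbb C$ if $s\in\mathfrak p$, and otherwise $K^c$ is finite over $\mathbb C(s)$.

Elements of $N^c$ that are independent over $K^c$ are independent over $K$. To see this, apply the operators $\{r,-\}$ to a shortest relation having one coefficient equal to $1$.

If $s\in\mathfrak p$, it follows that $N^c$ is finite dimensional. Otherwise $N^c$ is a torsion-free graded $\mathbb C[s]$-module of finite rank whose degrees are bounded below. Such a module is finitely generated. ∎

**3.2.** Fix $\alpha\in\Delta$. Put $B^j=\bigoplus_{\alpha(\chi)=j}B_\chi$, and define $R^j$ similarly. Set
$$C_\alpha=B^0\Big/\sum_{j>0}B^{-j}B^j,\qquad \overline R=R^0\Big/\sum_{j>0}R^{-j}R^j .$$
The element $h_\alpha$ is central in $C_\alpha$.

**Proposition.** *The element $h_\alpha$ is algebraic in $C_\alpha$, and its finite set of eigenvalues $S_\alpha$ lies in $\mathbb Q$. The function $\alpha$ is nilpotent in $\overline R$.*

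*Proof.* The space $\operatorname{Spec}\overline R$ is the fixed locus of $\alpha$ in $\widehat Y$. For each leaf $L$ of $\widehat Y$, the fixed locus $L^\alpha$ is smooth and symplectic. Its tangent spaces are spanned by hamiltonian fields of $\alpha$-invariant functions. Hence $\overline R$ has finitely many leaves, and so does its quotient $\operatorname{gr}C_\alpha$.

By Lemma 3.1 with $s=0$, both rings have finite dimensional Poisson centres. The element $\alpha\in\overline R$ is Poisson central of positive degree, so it is nilpotent. Symbols of central elements are Poisson central, so the centre of $C_\alpha$ is finite dimensional. Rationality is proved in the appendix. ∎

Call a weight module over $B$ *$\alpha$-bounded* if its weights lie in one coset of $\Lambda$ and $\operatorname{Re}\alpha$ is bounded above on them. Its top $\alpha$-eigenspace is a $C_\alpha$-module, so all its weights $\nu$ satisfy $\alpha(\nu)\in S_\alpha-\mathbb N$. Let $W_\alpha\subset P$ be the set of all weights of all $\alpha$-bounded modules. We define
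$$E_\alpha=\{t\in\mathbb C:\ W_\alpha\cap\{\alpha=t\}\text{ is Zariski dense in the hyperplane }\{\alpha=t\}\}.$$
Then $E_\alpha\subset S_\alpha-\mathbb N$.

**3.3.** For $\chi\in\Lambda$, put $J_\chi=B_0/B_{-\chi}B_\chi$ and
$$Z_\chi=\{\lambda\in P:\ J_\chi/J_\chi(h-\lambda)\ne0\}.$$
If $\lambda\notin Z_\chi$, then $1=\sum g_if_i$ in $A_\lambda$ for some $f_i\in B_\chi$ and $g_i\in B_{-\chi}$. In that case $Q_\lambda$ is a direct summand of a finite sum of copies of $Q_{\lambda+\chi}$.

**Lemma.** *The set $Z_\chi$ is constructible. If it meets an affine hyperplane $H$ in a dense subset, then it contains $H$.*

*Proof.* The $\mathbb C[P]$-algebra $J_\chi$ has a filtration whose associated graded is a finitely generated commutative $\mathbb C[P]$-algebra. So generic freeness applies over every subvariety of $P$. This gives constructibility. Under the second hypothesis, it also shows that $J_\chi$ is free and nonzero over a dense open subset of $H$.

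Let $\lambda\in H$. We may assume that $\dim H>0$. Choose a line $\ell\subset H$ through $\lambda$ that meets this open set, and let $s$ be an affine coordinate on $\ell$ vanishing at $\lambda$. Let $J$ be the quotient of $J_\chi\otimes_{\mathbb C[P]}\mathbb C[\ell]$ by its $\mathbb C[s]$-torsion. Then $J\ne0$.

The ring $\operatorname{gr}J$ is a graded Poisson quotient of $\mathbb C[\mathcal Y\times_P\ell_0]$, where $\ell_0$ is the line through the origin parallel to $\ell$. Each $\mathcal Y_p$ has finitely many leaves. By Lemma 3.1, the centre of $J$ is therefore finite over its polynomial subring $\mathbb C[s]$. Hence $s$ is not invertible in $J$, and so $\lambda\in Z_\chi$. ∎

## 4. Proof of Theorem 1.4

We prove the theorem for every chamber $\theta$. Write $\Delta^\theta$ for the set of $\alpha\in\Delta$ that are positive on $\theta$.

**4.1.** Let $F$ be a face of codimension one, with equation $\alpha$. Let $\theta_+$ and $\theta_-$ be the adjacent chambers, with $\alpha$ positive on $\theta_+$. Both $U^{\theta_\pm}$ are contained in $U^F$.

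**Lemma.** *Let $\nu\in\mu+\Lambda$. The restriction map*
$$R\Gamma(U^F,Q_\mu)_\nu\longrightarrow R\Gamma(U^{\theta_\pm},Q_\mu)_\nu$$
*is a quasi-isomorphism if $\pm\alpha(\nu-\mu)\ge0$.*

*Proof.* Put $\psi=\nu-\mu$. By $(*)$ and the Koszul resolution of $R/P^*R$, it suffices to prove the same statement for the weight $\psi$ part of $R$.

Consider the projective birational map $\rho:\mathcal X^{\theta_\pm}\to U^F/\!/T$. Every contracted curve pairs to zero with $F$ and positively with $\theta_\pm$. Its class is therefore a positive multiple of $\pm\alpha$. So $\mathcal O(\psi)$ is $\rho$-nef, and $R^{>0}\rho_*\mathcal O(\psi)=0$ by Kawamata–Viehweg vanishing.

Finally, $\rho_*\mathcal O(\psi)$ is the weight $\psi$ part of $\mathcal O_{U^F}$, because $\widehat Y$ is normal and $U^{\theta_\pm}$ has complement of codimension at least two. ∎

**4.2.** The next lemma lets us test vanishing far out along a wall.

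**Lemma.** *Let $0\neq\chi\in\Lambda$, and let $C$ be a bounded complex of weight modules over $B$. Suppose that each term is a finite sum of graded $B_f$-modules, for various homogeneous $f\in R_\chi$. If $C_{\lambda+m\chi}$ is acyclic for all $m\ge m_0$, then $C_\lambda$ is acyclic.*

*Proof.* We may assume that $m_0\geq1$. Let $V=\bigoplus_{m\ge0}B_{m\chi}$. Its associated graded ring is finitely generated. Lift a graded free resolution of $\operatorname{gr}(V/V_{\ge m_0})$ to a filtered free resolution $G_\bullet$ of $V/V_{\ge m_0}$. We may take $G_0=V$, and for $i>0$ we may take $G_i$ to be finitely generated in weights $m\chi$ with $m\geq m_0$.

The associated graded of $B_f\otimes_VG_\bullet$ computes $\operatorname{Tor}^{\operatorname{gr}V}(R_f,\operatorname{gr}(V/V_{\ge m_0}))$. This vanishes, since $f$ acts on it both invertibly and nilpotently. By $(*)$, the complex $B_f\otimes_VG_\bullet$ is acyclic. It is bounded above and consists of free modules, so it is contractible.

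It follows that $\operatorname{Hom}_V(G_\bullet,C)$ is acyclic. In weight $\lambda$, the column of this double complex indexed by $G_0$ is $C_\lambda$. The other columns are sums of complexes $C_{\lambda+m\chi}$ with $m\ge m_0$, which are acyclic. Since $C$ is bounded, $C_\lambda$ is acyclic. ∎

**4.3. Proposition.** *If $\alpha(\lambda)\notin E_\alpha$ for all $\alpha\in\Delta^\theta$, then $\Gamma^\theta_\lambda$ is exact.*

*Proof.* Let $\mu\in\lambda+(\theta\cap\Lambda)$. By (S1) and descending induction on cohomological degree, it is enough to show that $H^{>0}(U^\theta,Q_\mu)_\lambda=0$.

A general segment from $\theta$ to $-\theta$ crosses each wall once, in a face of codimension one. Consider one such crossing, from $\theta_+$ through $F$ to $\theta_-$. The equation $\alpha$ of $F$ that is positive on $\theta_+$ lies in $\Delta^\theta$. Thus $\alpha(\lambda-\mu)<0$, and Lemma 4.1 gives
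$$R\Gamma(U^F,Q_\mu)_\lambda\simeq R\Gamma(U^{\theta_-},Q_\mu)_\lambda .$$

Let $C$ be the cone of $R\Gamma(U^F,Q_\mu)\to R\Gamma(U^{\theta_+},Q_\mu)$. We claim that $C_\lambda$ is acyclic. By Lemma 4.1, the $B$-module $H^*(C)$ is $\alpha$-bounded, so its weights lie in $W_\alpha$. Since $\alpha(\lambda)\notin E_\alpha$, some nonzero polynomial $g$ on the hyperplane $\{\alpha=\alpha(\lambda)\}$ vanishes at all weights of $H^*(C)$ in that hyperplane. If $\dim P=1$, this proves the claim.

Otherwise, $F\cap\Lambda$ is Zariski dense in $\ker\alpha$. So we can choose a sufficiently divisible $\chi\in F\cap\Lambda$ such that $g$ does not vanish identically on the line $\lambda+\mathbb C\chi$. Then $C_{\lambda+m\chi}$ is acyclic for $m\gg0$. Compute $C$ using a cover of $U^F$ by the nonvanishing loci of elements of $R_\chi$, and a cover of $U^{\theta_+}$ refining it. Lemma 4.2 now proves the claim.

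Therefore $R\Gamma(U^{\theta_+},Q_\mu)_\lambda\simeq R\Gamma(U^{\theta_-},Q_\mu)_\lambda$. Crossing all the walls gives
$$R\Gamma(U^\theta,Q_\mu)_\lambda\simeq R\Gamma(U^{-\theta},Q_\mu)_\lambda .$$
The line bundle $\mathcal O(\lambda-\mu)$ is ample on $X^{-\theta}$. By $(*)$, the right side has no higher cohomology. ∎

**4.4. Proposition.** *Suppose that $\Gamma^\theta_\lambda$ is exact. Then $\lambda\notin Z_\chi$ for every $\chi\in\theta\cap\Lambda$ such that $\mathcal O(\chi)$ is globally generated on $X^\theta$.*

*Proof.* For $m\ge1$, choose $f_1,\dots,f_r\in B_{m\chi}$ whose symbols generate $\mathcal O(m\chi)$ on $X^\theta$. They define a surjection $\mathcal D_{\lambda,\lambda+m\chi}^{\oplus r}\to\mathcal D_\lambda$, which splits by exactness. Taking $m$ large and using (S1), we see that no coherent $\mathcal D_\lambda$-module has higher cohomology.

Taking $m=1$ gives $1=\sum g_if_i$ with $g_i\in H^0(X^\theta,\mathcal D_{\lambda,\lambda+\chi})$. It remains to lift the $g_i$ to $B_{-\chi}$.

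Put $N^i=H^i(U^\theta,B)_{-\chi}$. The groups $H^i(\mathcal X^\theta,\mathcal O(-\chi))$ are finitely generated over $\mathbb C[\mathcal Y]$. By $(*)$, the filtration on $N^i$ is therefore bounded below, and $\operatorname{gr}N^i$ is a subquotient of the corresponding group. So $N^i$ is a noetherian left $B_0$-module, and $N^0=B_{-\chi}$. The Koszul resolution of $Q_{\lambda+\chi}$ gives a spectral sequence
$$H_j(h-\lambda;N^i)\ \Longrightarrow\ H^{i-j}(X^\theta,\mathcal D_{\lambda,\lambda+\chi}).$$

Let $\mathfrak m\subset B_0$ be the ideal generated by the central elements $h-\lambda$. It has the Artin–Rees property. Hence, if $N^i=\mathfrak mN^i$, then every subquotient $N'$ of a finite sum of copies of $N^i$ satisfies $N'=\mathfrak mN'$. In particular, if $H_0(h-\lambda;N^i)$ vanishes, then all the Koszul homology of $N^i$ vanishes.

Suppose that some $N^i$ with $i>0$ has nonzero Koszul homology, and take $i$ maximal. Then $H_0(h-\lambda;N^i)$ is nonzero and survives in the spectral sequence. This contradicts the vanishing of higher cohomology. So no such $i$ exists, and $B_{-\chi}$ surjects onto $H^0(X^\theta,\mathcal D_{\lambda,\lambda+\chi})$. ∎

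**4.5. Completion of the proof.** One implication of Theorem 1.4 is Proposition 4.3. For the other, suppose that $t=\alpha(\lambda)\in E_\alpha$ for some $\alpha\in\Delta^\theta$. Choose a globally generated $\chi\in\theta\cap\Lambda$ with $t+\alpha(\chi)>\max S_\alpha$.

In any $\alpha$-bounded module, $B_\chi$ kills every vector whose weight lies in $H=\{\alpha=t\}$. Hence $W_\alpha\cap H\subset Z_\chi$. This subset is dense in $H$, so $\lambda\in Z_\chi$ by Lemma 3.3. By Proposition 4.4, the functor $\Gamma^\theta_\lambda$ is not exact. ∎

## 5. Proof of Theorem 1.5

**5.1. Finite global dimension.** For each chamber $\theta$, fix $\chi_\theta\in\theta\cap\Lambda$ such that $\mathcal O(\chi_\theta)$ is globally generated on $X^\theta$. We may arrange that $\chi_{-\theta}=-\chi_\theta$.

By Propositions 4.3 and 4.4, the set $Z_{\chi_\theta}$ lies in the countable union of the hyperplanes $\{\alpha=t\}$ with $t\in E_\alpha$. It is constructible, so it lies in finitely many of them. Hence there are finite sets $T_\alpha\subset\mathbb Q$, with $T_{-\alpha}=-T_\alpha$, such that
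$$Z_{\chi_\theta}\subset\bigcup_{\alpha\in\Delta}\{\nu:\alpha(\nu)\in T_\alpha\}\qquad\text{for all }\theta .$$
Define the finite set $\Sigma_\alpha=(T_\alpha-\mathbb N)\cap[0,\infty)$.

Suppose that $\alpha(\lambda)\notin\Sigma_\alpha$ for all $\alpha$. Choose $\theta$ whose closure contains $\operatorname{Re}\lambda$, and put $\chi=\chi_\theta$. For $\alpha\in\Delta^\theta$ we have $\operatorname{Re}\alpha(\lambda)\ge0$, so $\alpha(\lambda)\notin T_\alpha-\mathbb N$. Consequently
$$\lambda+m\chi\notin Z_\chi\cup Z_{-\chi}\qquad\text{for all }m\ge0.$$

By 3.3, each of $Q_{\lambda+m\chi}$ and $Q_{\lambda+(m+1)\chi}$ is a summand of a finite sum of copies of the other. The same then holds for $\mathcal D_\lambda$ and $\mathcal D_{\lambda,\lambda+m\chi}$ on $X^\theta$. By (S1), $\mathcal D_\lambda$ is a projective generator of the category of coherent modules on $X^\theta$. Thus $\Gamma_\lambda^\theta$ is an equivalence, and $A_\lambda$ has finite global dimension by (S2). This proves part (1).

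**5.2. Derived localization.** We now work on $X$ and write $\mathcal D=\mathcal D_\lambda$ and $A=A_\lambda$. The argument is of the type used in [MN1].

The functor $R\Gamma$ induces a map
$$R\operatorname{Hom}_{\mathcal D}(M,\mathcal D)\longrightarrow R\operatorname{Hom}_A(R\Gamma M,A).\tag{5.2.1}$$
We claim that it is an isomorphism for every bounded coherent complex $M$. By (S2), we may take $M=\mathcal D_{\lambda,\mu}$. Represent $R\Gamma M$ by a bounded above complex of finitely generated filtered free modules. The associated graded of (5.2.1) is then
$$R\Gamma(X,\mathcal O(\mu-\lambda))\longrightarrow R\operatorname{Hom}_{\mathbb C[Y]}\bigl(R\Gamma(X,\mathcal O(\lambda-\mu)),\mathbb C[Y]\bigr).$$
This is an isomorphism by Grothendieck duality, because $X\to Y$ is crepant and $Y$ has rational singularities. The claim follows from $(*)$.

Assume that $A$ has finite global dimension. Then $L=\mathcal D\otimes^L_A-$ is a fully faithful left adjoint of $R\Gamma$ on bounded derived categories. Its image is the thick subcategory generated by $\mathcal D$. For any $M$ there is a triangle $LR\Gamma M\to M\to M'$ with $R\Gamma M'=0$. By (5.2.1), there are no nonzero maps from $M'$ to the image of $L$. So the triangle splits.

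Take $M=\mathcal D_{\lambda,\lambda+m\chi}$, with $\chi$ ample and $m$ large. Its endomorphism ring is a domain, so one of the two summands is zero. Since $\operatorname{Hom}(M,\mathcal D)\ne0$, the zero summand is $M'$. These objects generate the derived category by (S2). Hence $L$ and $R\Gamma$ are equivalences.

A derived equivalence of this form restricts to an equivalence of abelian categories if and only if $\Gamma_\lambda$ is exact. Theorem 1.4 now completes the proof of part (2).

For the corollary, choose $N$ to be a common denominator of all the sets $S_\alpha$ and $\Sigma_\alpha$ that also bounds the absolute values of their elements. ∎

## 6. Appendix: Rationality of highest weights

**6.1.** Let $b\in S_\alpha$. We complete the proof of Proposition 3.2 by showing that $b\in\mathbb Q$.

We first record a symmetry. The action of an element $\zeta\in\mathbb C^\times$ with $\zeta^d=-1$ reverses the Poisson bracket on $R$. By the uniqueness of $B$, it lifts to an anti-automorphism $\sigma$ of $B$, which we may take to preserve weights. Then $\sigma(h_x)+h_x$ is central, and hence a scalar. Passing to the opposite quantization negates the period [BPW, §3], so this scalar is zero by the normalization in 2.5. Thus $\sigma$ carries $C_\alpha$ to $C_{-\alpha}$, and
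$$h_\alpha\text{ has the eigenvalue }b\text{ on }C_\alpha\text{ and the eigenvalue }-b\text{ on }C_{-\alpha}.\tag{6.1.1}$$

Spread out all the data over a finitely generated subring $\mathbf k\subset\mathbb C$ that contains $b$ and is smooth over $\mathbb Z$. After localizing $\mathbf k$, the following hold at each geometric closed point $k$, whose characteristic we denote by $p$.

1. We have $p>\max(d,2)$. The ring $R_k$ is a normal Cohen–Macaulay domain. Its smooth locus $Y^\circ$ is symplectic, with complement of codimension at least four. In particular, $H^1(Y^\circ,\mathcal O)=0$.
2. There are no nonzero two-forms of degree $\le0$ on $Y^\circ$.
3. The function $\alpha$ is nilpotent in $\overline R_k$, and (6.1.1) holds over $k$.
4. Every $\Lambda$-graded filtered Poisson deformation of $R_k$ is trivial as a $\Lambda$-graded deformation.

The first three follow from generic freeness. Statement (4) holds over $\mathbb C$ by 2.3 and the conjugacy of lifts of $T$. Fix homogeneous generators, relations and syzygies for $R$. A deformation is then given by finitely many lower order coefficients subject to polynomial conditions, and so is a trivialization. Chevalley's constructibility theorem therefore transfers (4) to all points of a localization of $\mathbf k$.

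From now on we drop the subscript $k$ from $R$ and $B$. We write $R^{(p)}$ for the subring of $p$-th powers, which is the Poisson centre of $R$.

**6.2.** Write $H_a=\{a,-\}$. Let $D$ be a derivation of $B$ of degree at most $e$. Its symbol in degree $e$ is a Poisson derivation $\xi$ of $R$. This corresponds to the closed one-form $\gamma$ on $Y^\circ$, of degree $e+d$, defined by $\gamma(H_a)=\xi(a)$.

Let $\mathsf C$ be the Cartier operator. It satisfies
$$(\mathsf C\gamma)(v)^p=\gamma(v^p)-v^{p-1}\gamma(v)$$
for vector fields $v$. Since $H^1(Y^\circ,\mathcal O)=0$, its kernel on global closed forms is $dR$.

Say that an element of $B$ of degree $m$ has *defect at least $j$* if its adjoint action has degree at most $m-j$. If the symbol of an element $u$ is not in $R^{(p)}$, then $\operatorname{ad}u$ has degree exactly $\deg u-d$.

**Lemma.** *Suppose that each homogeneous element of $R^{(p)}$ has a lift of defect greater than $pd$. Let $w$ be such a lift of $a^p$, where $\deg a=m$. Then $D(w)$ has degree at most $e+pm-(p-1)d$, and its symbol in that degree is $-(\mathsf C\gamma)(H_a)^p$.*

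*Proof.* Let $\tilde a$ lift $a$. The derivation $\operatorname{ad}(\tilde a^p)=(\operatorname{ad}\tilde a)^p$ has degree at most $pm-pd$. Successively subtracting lifts of elements of $R^{(p)}$, we obtain
$$w=\tilde a^p-c+\sum w_i .$$
Here $\deg c\le pm-(p-1)d$, and each $w_i$ is a lift, of defect greater than $pd$, of a $p$-th power of smaller degree.

Let $\bar c$ be the symbol of $c$ in degree $pm-(p-1)d$. Comparing adjoint actions gives $H_{\bar c}=H_a^p$. By induction on $m$, the elements $D(w_i)$ do not contribute in the degree under consideration. Since $D(\tilde a^p)=(\operatorname{ad}\tilde a)^{p-1}D(\tilde a)$, the required symbol is
$$H_a^{p-1}\gamma(H_a)-\gamma(H_a^p)=-(\mathsf C\gamma)(H_a)^p.\qquad∎$$

**6.3. Proposition.** *The centre $\mathcal Z$ of $B$ satisfies $\operatorname{gr}\mathcal Z=R^{(p)}$.*

*Proof.* The inclusion $\operatorname{gr}\mathcal Z\subset R^{(p)}$ is clear. Let $j$ be the supremum of the integers $j'$ such that every homogeneous element of $R^{(p)}$ has a lift of defect at least $j'$. Taking $p$-th powers in $B$ shows that $j\ge pd$. A derivation of sufficiently negative degree is zero, so it suffices to prove that $j=\infty$.

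Suppose that $j$ is finite. For $z\in R^{(p)}$ of degree $m$, choose a lift $\tilde z$ of defect at least $j$. Let $\gamma(z)$ be the closed form given by the symbol of $\operatorname{ad}\tilde z$ in degree $m-j$.

Modulo $dR$, this form does not depend on the lift. Indeed, let $u$ be the difference of two lifts. As long as $\deg u>m-j+d$, the symbol of $u$ lies in $R^{(p)}$. We may subtract a lift of that symbol of defect at least $j$, without changing $\gamma(z)$. What eventually remains contributes an exact form.

It follows that $\varphi(a)=\mathsf C\gamma(a^p)$ defines a derivation from $R$ to the one-forms on $Y^\circ$. If $\varphi$ were zero, every $\gamma(z)$ would be exact, and every lift could be corrected to have defect at least $j+1$. So $\varphi\ne0$.

The degree of $\varphi$ is $-(j-d)/p$, so $p$ divides $j-d$. Since $j\ge pd$ and $p>d$, we get $j-d\ge pd$. Hence the nonzero biderivation
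$$\beta(a,a')=\varphi(a)(H_{a'})$$
has degree at most $-2d$.

Lemma 6.2 now applies. It shows that the commutator of the chosen lifts of $a^p$ and $a'^p$ has symbol $-\beta(a,a')^p$, in a degree that is symmetric in $a$ and $a'$. So $\beta$ is skew. Via the symplectic form, it is a nonzero two-form of degree at most zero. This contradicts 6.1(2). ∎

**6.4.** The algebra $B$ has a flat filtered lift to the Witt vectors of length two. As in [BKK], the formula
$$\{z,w\}=-p^{-1}[\tilde z,\tilde w]\bmod p$$
defines a Poisson bracket on $\mathcal Z$, where the tildes now denote lifts to Witt vectors.

Suppose that $z$ has symbol $a^p$. The derivation $p^{-1}\operatorname{ad}\tilde z$ of $B$ has symbol $a^{p-1}H_a$. The corresponding form is $-a^{p-1}da$, whose Cartier image is $-da$. If $w\in\mathcal Z$ has symbol $a'^p$, Lemma 6.2 shows that $\{z,w\}$ has degree at most $p(\deg a+\deg a'-d)$, with symbol $\{a,a'\}^p$ in that degree.

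Now divide all degrees and weights by $p$, and twist the scalars by Frobenius. Then $\mathcal Z$ becomes a $\Lambda$-graded filtered Poisson deformation of $R$. By 6.1(4), there is a $\Lambda$-graded Poisson isomorphism $\Phi:\mathcal Z\to R$ inducing the identity on associated graded rings.

**6.5. Completion of the proof.** The element $z=h_\alpha^p-h_\alpha$ is central in $B$. Let $w\in\mathcal Z$ have weight $p\chi$ in $B$. A direct computation modulo $p^2$ gives
$$[\tilde z,\tilde w]=-p\,\alpha(\chi)\,\tilde w,$$
and so $\{z,w\}=\alpha(\chi)w$. Therefore $\Phi(z)-\alpha$ is Poisson central. Its degree is at most $d<p$, so it is a constant.

Grade $\mathcal Z$ by $\alpha$. By 6.1(3), there is a scalar $\kappa$ such that $z-\kappa$ is nilpotent in
$$\mathcal Z^0\Big/\sum_{j>0}\mathcal Z^{-j}\mathcal Z^j .$$
This commutative ring maps to both $C_\alpha$ and $C_{-\alpha}$. By (6.1.1),
$$b^p-b=\kappa=-(b^p-b).$$
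Since $p$ is odd, $b^p=b$ in $k$.

This holds at every closed point of $\operatorname{Spec}\mathbf k$. Hence $b$ is algebraic, and its minimal polynomial splits modulo almost every prime. By the Chebotarev density theorem, $b\in\mathbb Q$. ∎
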